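\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\ddc}{d'd''}
\newcommand{\hchi}{\widehat{\chi}}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\rmax}{rmax}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{subsection}

\title{Non-archimedean Morse inequalities and Kodaira embedding}
\author{Claude}
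\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Motivation}
The subject of this paper is the effect of curvature on coherent cohomology over a non-archimedean field. We begin with the complex-analytic model. Let $L$ be a hermitian line bundle on a connected compact complex manifold $X$ of dimension $n$. If the curvature of $L$ is positive, then Kodaira's theorem says that $L$ is ample. Grauert and Riemenschneider \cite{GR} conjectured that $X$ is still Moishezon when the curvature is only semipositive, provided that it is positive on a dense open set. This was proved by Siu \cite{Siu}. Demailly \cite{Dem} then derived it from his holomorphic Morse inequalities, which need no positivity at all: they bound $h^q(X,L^m)$, as $m\to\infty$, by the integral of the $n$th power of the curvature over the set where the curvature has index $q$.

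Chambert-Loir and Ducros \cite{CD} have constructed real differential forms on Berkovich spaces, so smooth metrics, curvature forms, and their integrals make sense over any complete non-archimedean field $k$. The first question that they raise under ``Perspectives'' in the introduction to \cite{CD25} is what a K\"ahler form should be in this theory, and whether Kodaira's theorem has an analogue. There are two obstacles. Pointwise positivity cannot be required, since a curvature form vanishes near every rigid point and its top power is carried by a thin polyhedral subset of $X$. Also, the Dolbeault complex of the theory consists of real vector spaces and does not compute coherent cohomology, so the Hodge-theoretic proofs over $\mathbf{C}$ cannot be imitated.

The substitutes for Demailly's theorem that are available over general fields concern algebraic varieties. If $L=A\otimes B^{-1}$ with $A$ and $B$ nef on a projective variety, then the cohomology of $L^m$ is bounded in terms of the numbers $(A^{n-j}\cdot B^j)$. Angelini \cite{Ang} proved this algebraically in characteristic $0$; for arbitrary fields see Lazarsfeld's appendix to \cite{BGJKM}. In \cite{BGJKM} such bounds are applied on special fibers of projective models in order to study non-archimedean volumes. Cadorel \cite{Cad1,Cad2} has obtained finer inequalities, in which the input is a stratification by successive divisors. A proper analytic space, however, may have no divisors and no useful nef line bundles. We shall prove Demailly's inequalities for such spaces in their original form, with curvature integrals, and use them to answer the question of Chambert-Loir and Ducros.

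\subsection{Results}
Let $X$ be a proper $k$-analytic space of pure dimension $n$, and let $\overline L$ be a line bundle $L$ on $X$ with a smooth metric. If $s$ is a local generator of $L$, then locally
$$-\log\|s\|=g(\log|f_1|,\dots,\log|f_N|)$$
with invertible functions $f_i$ and a smooth function $g$ on $\R^N$. We let $X(j)$ be the set where the Hessian of $g$, restricted to an $n$-dimensional face of the tropicalization, is nondegenerate with $j$ negative eigenvalues. (See \S\ref{indexsec} for the precise definition.) Put $X(\le q)=\bigcup_{j\le q}X(j)$.

\begin{theorem}\label{morse}
Let $E$ be a vector bundle of rank $r$ on $X$. For every $q\ge 0$, as $m\to\infty$ we have
$$\sum_{j=0}^q(-1)^{q-j}h^j(X,E\otimes L^m)\le r\,\frac{m^n}{n!}\int_{X(\le q)}(-1)^q c_1(\overline L)^n+o(m^n),$$
with equality for $q=n$. In particular,
$$h^q(X,E\otimes L^m)\le r\,\frac{m^n}{n!}\int_{X(q)}(-1)^q c_1(\overline L)^n+o(m^n).$$
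\end{theorem}

There is no restriction on the characteristic or the residue characteristic of $k$, and its absolute value may be trivial. The space $X$ need not be algebraic, smooth, or reduced. Theorem \ref{local} gives a version for metrics that are not smooth.

For the two applications we assume that the absolute value of $k$ is nontrivial, so that $X$ amounts to a proper rigid space. We call a smooth $(1,1)$-form \emph{semipositive} if it is locally $\ddc$ of a smooth plurisubharmonic function. The first application is the Grauert--Riemenschneider criterion, in Demailly's strong form.

\begin{theorem}\label{gr}
Assume that $X$ is geometrically reduced and geometrically irreducible, and that $\int_{X(\le1)}c_1(\overline L)^n>0$. Then $h^0(X,L^m)\ge cm^n$ for some $c>0$ and all large $m$, and $X$ is Moishezon; that is, it has $n$ algebraically independent meromorphic functions. This applies whenever $c_1(\overline L)$ is semipositive and $c_1(\overline L)^n\ne0$.
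\end{theorem}

On a compact complex manifold, a semipositive form $\omega$ is positive exactly when, for every smooth $\theta$, the form $\omega+\varepsilon\,dd^c\theta$ is semipositive for small $\varepsilon$. In the non-archimedean setting this is too much to ask. We propose to ask it only for enough bump functions to cover the space.

\begin{definition}\label{kahler}
A smooth $(1,1)$-form $\omega$ on $X$ is \emph{K\"ahler} if it is semipositive and for every $x\in X$ there is a smooth function $\theta$ on $X$, supported in the interior of a strictly affinoid domain, such that $\theta(x)>0$ and $\omega+\ddc\theta$ is semipositive.
\end{definition}

K\"ahler forms make up a convex cone, and they remain K\"ahler upon adding a semipositive form or restricting to a closed analytic subspace. With this notion Kodaira's theorem holds.

\begin{theorem}\label{kodaira}
For a line bundle $L$ on an arbitrary proper $k$-analytic space $X$, the following are equivalent.
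\begin{enumerate}
\item[(a)] $X$ is the analytification of a projective $k$-scheme and $L$ is ample.
\item[(b)] $L$ has a smooth metric whose curvature form is K\"ahler.
\item[(c)] $L$ has a smooth metric with semipositive curvature such that $c_1(\overline L|_Z)^{\dim Z}\neq0$ for every integral closed analytic subspace $Z$ of positive dimension.
\item[(d)] For every such $Z$, the bundle $L|_Z$ has a smooth metric with $\int_{Z(\le1)}c_1^{\dim Z}>0$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $X=(\mathbf{G}_m^n)^{\rm an}/\Lambda$ be a compact analytic torus, algebraic or not, and let $L$ be given by a cocycle of monomials. A suitable quadratic polynomial in the $\log|z_i|$ defines a smooth metric on $L$. If its Hessian is nondegenerate of index $q$, then $X(j)$ is negligible for $j\ne q$. The equality for Euler characteristics then forces all inequalities in Theorem \ref{morse} to be equalities. Thus the constant is sharp in every degree.
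\end{example}

\begin{example}
By Conrad and Temkin \cite[Thm.~1.2.1, \S2.3, \S3.3]{CT}, a proper algebraic space over a nontrivially valued $k$ has a proper analytification for which GAGA holds. Hence Theorem \ref{morse} bounds coherent cohomology on such an algebraic space, and Theorem \ref{kodaira} tells us when it is a projective scheme. The bounds are available over an abstract field $\kappa$ of any characteristic, by extending scalars to $\kappa(\!(t)\!)$.
\end{example}

\subsection{Strategy of proof}
Suppose first that the metric comes from a formal model $(\fX,\fL)$. By semicontinuity, the cohomology on $X$ is bounded by that on the special fiber, and to leading order the latter is a sum of contributions from the irreducible components $V$. Each $V$ is a proper algebraic variety, and it corresponds to a point $x_V$ of the Berkovich space. If $-\log\|s\|=u-v$ near $x_V$ with $u$ and $v$ convex and piecewise linear, then $\fL|_V$ is a difference of globally generated line bundles. The algebraic Morse inequalities therefore bound the contribution of $V$ in terms of the masses at $x_V$ of the measures $\binom nj(\ddc u)^{n-j}\wedge(\ddc v)^j$. The gain over the global algebraic inequalities is that $u$ and $v$ can be chosen independently at different points.

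To keep this freedom when passing to limits, we glue local approximations of the metric by taking maxima, in the manner of Richberg \cite{Ric}, and we confine the transitions to a set of small measure. Finally, for a smooth metric we choose $u$ and $v$ on small pieces of $X$ so that their Hessians are close to the positive and negative parts of the curvature. The $j$th measure is then close to $|c_1(\overline L)^n|$ on $X(j)$ and close to $0$ elsewhere.

\subsection{Overview of paper}
In \S\ref{formsec} we recall what is needed about forms and define the index sets. In \S\ref{mainsec} we state the general inequality, deduce Theorem \ref{morse} from it, and reduce it to the piecewise linear case. That case is settled in \S\ref{modelsec} by means of formal models. Theorems \ref{gr} and \ref{kodaira} are proved in \S\ref{appsec}.

\subsection{Conventions}
Analytic spaces are those of Berkovich, and ``integral'' means reduced and irreducible. We write $Y^\circ$ for the topological interior of $Y\subseteq X$, and $\sigma^\circ$ for the relative interior of a polytope $\sigma$. Measures are Radon measures. Numbered references to the work of Chambert-Loir and Ducros are to the first version \cite{CD}.

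In \S\S\ref{formsec}--\ref{modelsec}, $X$ is proper of pure dimension $n\ge1$. For real numbers $M_0,\dots,M_n$ we put $M_j=0$ for $j>n$ and
$$S_q(M_\bullet)=\sum_{j=0}^q(-1)^{q-j}M_j.$$
For a coherent sheaf $F$ on a proper analytic space or proper scheme of dimension $n$, we put
$$\chi_q(F)=\sum_{j=0}^q(-1)^{q-j}h^j(F),\qquad \hchi_q(F,L)=\limsup_{m\to\infty}\frac{n!}{m^n}\,\chi_q(F\otimes L^m).$$
Both are subadditive in short exact sequences $0\to F'\to F\to F''\to0$, because $\chi_q(F')+\chi_q(F'')-\chi_q(F)$ is the rank of ${\rm H}^q(F'')\to{\rm H}^{q+1}(F')$.

\tableofcontents

\section{Curvature forms and index sets}\label{formsec}

This section records the properties of Monge--Amp\`ere measures on which we rely. One further property, concerning formal models, is stated in \S\ref{specsec}.

\subsection{Charts and measures}
A \emph{chart} $(Y,\tau)$ is a compact analytic domain $Y\subseteq X$ together with a map $\tau=(\log|f_1|,\dots,\log|f_N|)$ to $\R^N$, where the $f_i$ are invertible on an open neighborhood of $Y$. The set $\tau(Y)$ is the support of a finite polyhedral complex of dimension at most $n$. A function is \emph{smooth} if every point is interior to a chart near which the function equals $g\circ\tau$ with $g\in C^\infty(\R^N)$. It is moreover \emph{plurisubharmonic} (psh) if $g$ can be taken to be convex on each face of $\tau(Y)$ \cite[\S5.5]{CD}. Smooth psh functions are stable under sums, restriction to closed analytic subspaces, and substitution into smooth convex functions that are nondecreasing in each variable.

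The function of this last kind that we need is the regularized maximum $\rmax_\delta(t_1,\dots,t_l)$, for $\delta>0$ \cite[I.5.18]{DemBook}. It commutes with adding a constant to all variables, it lies between $\max t_i$ and $\max t_i+\delta$, and any variable that is at least $\delta$ below the maximum can be omitted. In particular, some of the variables may equal $-\infty$, and $\rmax_\delta(t_1,t_2)=\max(t_1,t_2)$ when $|t_1-t_2|\ge\delta$.

For smooth functions $u_1,\dots,u_n$ on an open set, the form $\ddc u_1\wedge\dots\wedge\ddc u_n$ defines a signed measure. We use the following two features of its construction (\cite[\S\S3.7--3.11]{CD}; see also \cite{GJR}).

\medskip
\noindent(M1) Let $(Y,\tau)$ be a chart. Take a fine enough polyhedral decomposition of $\tau(Y)$, and choose affine coordinates on each $n$-dimensional face $\sigma$. There are positive measures $\lambda_\sigma$ on $Y$, with $\tau_*\lambda_\sigma$ a positive multiple of Lebesgue measure on $\sigma$, such that for all $g_1,\dots,g_n\in C^\infty(\R^N)$ we have on $Y$
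$$\ddc(g_1\circ\tau)\wedge\dots\wedge\ddc(g_n\circ\tau)=\sum_\sigma\bigl({\rm D}(H_\sigma g_1,\dots,H_\sigma g_n)\circ\tau\bigr)\,\lambda_\sigma.$$
Here $H_\sigma g$ is the Hessian of $g|_\sigma$, and ${\rm D}$ is the symmetric multilinear form with ${\rm D}(H,\dots,H)=\det H$.

\medskip
\noindent(M2) The measure on $X$ is the sum of the corresponding measures on the reduced irreducible components, weighted by their multiplicities. It is also the pushforward of the corresponding measure on $X_K$, for any complete valued extension $K/k$.

\subsection{Index sets}\label{indexsec}
The \emph{weight} of a metric on $L$ with respect to a local generator $s$ is $-\log\|s\|$. The metric is smooth if its weights are, and then $c_1(\overline L)=\ddc(-\log\|s\|)$. Suppose that the weight equals $g\circ\tau$ near a chart $(Y,\tau)$. Define $Y(j)$ to be the set of $x\in Y$ such that $\tau(x)\in\sigma^\circ$ for an $n$-dimensional face $\sigma$ and $H_\sigma g(\tau(x))$ is nondegenerate with exactly $j$ negative eigenvalues.

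\begin{lemma}
The sets $Y(j)$ obtained from different choices agree on overlaps, up to null sets for $|c_1(\overline L)^n|$.
\end{lemma}

\begin{proof}
Given two choices, form a chart on the overlap using the functions of both charts and the ratio of the two generators. In this chart the two functions $g$ differ on the tropicalization by a linear function, so they have the same Hessians along faces. It therefore suffices to compare $(Y,\tau,g)$ with $(Y',\tau',g\circ p)$, where $Y'\subseteq Y$ and $\tau=p\circ\tau'$ for a linear projection $p$.

Let $\sigma'$ be an $n$-dimensional face of $\tau'(Y')$. If $p$ is not injective on $\sigma'$, then $H_{\sigma'}(g\circ p)$ is degenerate, so $\sigma'$ contributes nothing to $c_1(\overline L)^n$. Otherwise, near almost every point of $\sigma'$ the map $p$ is an affine isomorphism onto an open subset of an $n$-dimensional face of $\tau(Y)$, and it identifies the two Hessians. We conclude by (M1).
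\end{proof}

Thus we get Borel sets $X(j)\subseteq X$, well defined up to null sets. Write a symmetric $n\times n$ matrix as $H=H_+-H_-$, its spectral decomposition into positive and negative parts, and define $\Delta_j(H)$ by
\begin{equation}\label{delta}
\det(H_++tH_-)=\sum_{j=0}^n\Delta_j(H)\,t^j.
\end{equation}
Each $\Delta_j$ is continuous. Diagonalizing $H$ shows that $\Delta_j(H)=|\det H|$ if $H$ has exactly $j$ negative eigenvalues, and that $\Delta_j(H)=0$ otherwise. Hence on a chart we have
\begin{equation}\label{density}
(-1)^j\,\mathbf 1_{X(j)}\,c_1(\overline L)^n=\sum_\sigma\bigl(\Delta_j(H_\sigma g)\circ\tau\bigr)\,\lambda_\sigma.
\end{equation}

\subsection{Local decompositions}
For an analytic domain $U\subseteq X$, let $\FS(U)$ be the set of \emph{Fubini--Study functions}
$$\frac1d\max_{1\le i\le l}(\log|g_i|+c_i),$$
where $d$ is a positive integer, $c_i\in\R$, and the $g_i\in\OO(U)$ have no common zero. This set is stable under sums, finite maxima, and positive rational multiples. Let $\CC(U)$ be its closure under uniform convergence. A smooth convex function on a compact convex subset of $\R^N$ is a uniform limit of finite maxima of affine functions with rational slopes, so its pullback along a tropicalization map belongs to $\CC$.

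Now let $U$ be open. Replacing $\max$ with $\rmax_\delta$ shows that every member of $\CC(U)$ is a uniform limit of smooth psh functions on $U$. The Bedford--Taylor theory of \cite[\S5.6]{CD} therefore gives the following.

\medskip
\noindent(M3) For $u_1,\dots,u_n\in\CC(U)$ there is a positive measure $\ddc u_1\wedge\dots\wedge\ddc u_n$ on $U$. It is the weak limit of the measures attached to any uniform approximations by smooth psh functions. In particular, it is local, it agrees with the previous measure for smooth functions, it is weakly continuous under uniform convergence of the $u_i$, and it satisfies (M2).

\begin{definition}
A \emph{local decomposition} of a continuous metric on $L$ is a triple $(U,u,v)$, where $U\subseteq X$ is open, $u,v\in\CC(U)$, and $u-v$ is the weight of some generator of $L|_U$. Its \emph{associated measures} are
$$\mu^j=\binom nj(\ddc u)^{n-j}\wedge(\ddc v)^j,\qquad 0\le j\le n.$$
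\end{definition}

If $u=g_1\circ\tau$ and $v=g_2\circ\tau$ are smooth, then by (M1) the density of $\mu^j$ with respect to $\lambda_\sigma$ is the coefficient of $t^j$ in $\det(H_\sigma g_1+tH_\sigma g_2)$. This should be compared with (\ref{delta}).

\section{Morse inequalities via local decompositions}\label{mainsec}

\subsection{Main inequality}
The following result allows unrelated decompositions on the different pieces of a partition. There is no correction term along the interfaces.

\begin{theorem}\label{local}
Let $L$ have a continuous metric, and let $(U_\alpha,u_\alpha,v_\alpha)$ be finitely many local decompositions of it, with associated measures $\mu^j_\alpha$. Let $X=\coprod B_\alpha$ be a Borel partition with $\overline{B}_\alpha\subseteq U_\alpha$, and put $M_j=\sum_\alpha\mu_\alpha^j(B_\alpha)$. For every vector bundle $E$ of rank $r$ and every $q\ge0$,
$$\hchi_q(E,L)\le r\,S_q(M_\bullet).$$
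\end{theorem}

The proof is given in \S\ref{gluesec} and \S\ref{modelsec}. We first explain how it implies Theorem \ref{morse}.

\subsection{The case of smooth metrics}

\begin{lemma}\label{optimal}
If the metric is smooth, then the data in Theorem \ref{local} can be chosen so that $M_j$ is arbitrarily close to $\int_{X(j)}(-1)^jc_1(\overline L)^n$ for all $j$ simultaneously.
\end{lemma}

\begin{proof}
By compactness we can partition $X$ into finitely many Borel sets, each having closure in the interior of a chart near which a weight has the form $g\circ\tau$. It suffices to treat one such set $B$, with chart $(Y,\tau)$. We may assume that $g$ has compact support, so $g+c|y|^2$ is convex on $\R^N$ for some $c>0$. This gives a first local decomposition
\begin{equation}\label{crude}
\bigl(Y^\circ,\ (g+c|y|^2)\circ\tau,\ c|y|^2\circ\tau\bigr),
\end{equation}
whose associated measures have bounded densities with respect to $\lambda=\sum_\sigma\lambda_\sigma$.

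Fix $\delta>0$. Choose compact sets $T_\sigma\subseteq\sigma^\circ$ such that $Y-\tau^{-1}(\bigcup T_\sigma)$ has $\lambda$-measure less than $\delta$. On $B-\tau^{-1}(\bigcup T_\sigma)$ we use (\ref{crude}). This piece contributes $O(\delta)$ both to $M_j$ and to the integral of (\ref{density}).

Next, let $y_0\in T_\sigma$ and put $H=H_\sigma g(y_0)$. Choose an open ball $D\subseteq\sigma^\circ$ around $y_0$, with closure in $\sigma^\circ$, on which $H_\sigma g$ is within $\delta$ of $H$ in operator norm. Since $\sigma$ is a face of maximal dimension, $D$ is open in $\tau(Y)$. Let $Q$ be a quadratic polynomial on $\R^N$ with $H_\sigma Q=H_-+\delta I$. On $D$ we have
$$H_\sigma(g+Q)=H_++\delta I+(H_\sigma g-H)\ge0.$$
Thus $Q$ and $g+Q$ are convex on $\overline D$, and
$$\bigl(Y^\circ\cap\tau^{-1}(D),\ (g+Q)\circ\tau,\ Q\circ\tau\bigr)$$
is a local decomposition. Its two Hessians are within $2\delta$ of $H_+$ and $H_-$ respectively. All matrices that occur range over a bounded set. By (\ref{delta}) and uniform continuity, the density of the $j$th associated measure therefore differs from $\Delta_j(H_\sigma g)\circ\tau$ by at most $\epsilon(\delta)$, where $\epsilon(\delta)$ is independent of $y_0$ and tends to $0$ with $\delta$.

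Partition each $T_\sigma$ into finitely many Borel sets $T$, each with closure in such a ball, and use the corresponding decomposition on $B\cap\tau^{-1}(T)$. By (\ref{density}), the total error on $B$ is at most $\epsilon(\delta)\lambda(Y)+O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morse}, granting Theorem \ref{local}]
The left side in Theorem \ref{local} does not depend on the data, so Lemma \ref{optimal} yields the first inequality for every $q$. Adding the inequalities for $q$ and $q-1$ gives the bound on $h^q$. Coherent cohomology vanishes above degree $n$, so the inequality for $q=n+1$ is the reverse of the one for $q=n$.
\end{proof}

\subsection{Gluing and reduction to piecewise linear metrics}\label{gluesec}
We now reduce Theorem \ref{local} to the following special case, which is proved in \S\ref{modelsec}.

\begin{theorem}\label{pl}
Assume that $k$ is algebraically closed with $|k^\times|=\R_{>0}$, and that $X$ is integral. Let $(O_\gamma,u_\gamma,v_\gamma)$ be finitely many local decompositions of a metric on $L$, with $X=\bigcup O_\gamma$ and $u_\gamma,v_\gamma\in\FS(O_\gamma)$. Let $\{\eta_\gamma\}$ be a continuous partition of unity subordinate to $\{O_\gamma\}$, and put $M_j=\sum_\gamma\int\eta_\gamma\,d\mu^j_\gamma$. For every coherent sheaf $F$ of generic rank $r$ and every $q\ge0$,
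$$\hchi_q(F,L)\le r\,S_q(M_\bullet).$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{local}, granting Theorem \ref{pl}]
\emph{Preliminary reductions.} The dimensions of coherent cohomology groups on a proper space are unchanged by extension of the ground field, and so are the $M_j$, by (M2). We may therefore assume that $k$ is as in Theorem \ref{pl}.

Let $X_i$ be the reduced irreducible components of $X$, with multiplicities $\ell_i$. The product of their ideals is nilpotent. Hence $E$ has a finite filtration in which each successive quotient is a coherent sheaf on some $X_i$, and the generic ranks along $X_i$ add up to $r\ell_i$. By subadditivity and (M2), it suffices to prove $\hchi_q(F,L)\le rS_q(M_\bullet)$ when $X$ is integral and $F$ is coherent of generic rank $r$.

Every point of a proper space has a base of affinoid neighborhoods. After subdividing the $B_\alpha$, we may thus assume that $\overline B_\alpha\subseteq Y_\alpha^\circ$ for an affinoid domain $Y_\alpha\subseteq U_\alpha$. Choose a compact neighborhood $D_\alpha\subseteq Y_\alpha^\circ$ of $\overline B_\alpha$, and let $s_\alpha$ be a generator of $L|_{U_\alpha}$ with weight $u_\alpha-v_\alpha$.

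\medskip
\emph{A reference measure.} For each nonempty set $I$ of indices, fix $\alpha_0\in I$, and on $\bigcap_{\alpha\in I}Y^\circ_\alpha$ put
$$s_I=s_{\alpha_0},\qquad u_I=u_{\alpha_0}+\sum_{\alpha\in I-\{\alpha_0\}}v_\alpha,\qquad v_I=\sum_{\alpha\in I}v_\alpha.$$
This is a local decomposition. Denote its associated measures by $\mu_I^j$. Let $\nu$ be the sum, over all $I$ and $j$, of the restrictions of $\mu_I^j$ to the compact sets $D_I=\bigcap_{\alpha\in I}D_\alpha$. It is a finite measure on $X$. Given $\delta>0$, choose compact sets $C_\alpha\subseteq B_\alpha$ whose union $C$ satisfies $\nu(X-C)<\delta$.

\medskip
\emph{A covering adapted to the partition.} Adding two Urysohn functions, we obtain a continuous function $t_\alpha:X\to[0,2]$ that vanishes outside $D_\alpha$, is at least $1$ on $\overline B_\alpha$, equals $2$ on $C_\alpha$, and is at most $1$ on $C_\beta$ for $\beta\ne\alpha$. The differences of members of $\FS(Y_\alpha)$ form a $\Q$-vector lattice that contains the constants. It separates points, since $Y_\alpha$ is affinoid and the lattice contains $\max(\log|g|,c)$ for all $g\in\OO(Y_\alpha)$ and $c\in\R$. By the Stone--Weierstrass theorem there are $a_\alpha,b_\alpha\in\FS(Y_\alpha)$ such that $\theta_\alpha=a_\alpha-b_\alpha$ satisfies $|\theta_\alpha-t_\alpha|<1/4$ on $Y_\alpha$.

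For $x\in X$, consider the indices $\alpha$ with $x\in Y_\alpha$, and let $I(x)$ consist of those for which $\theta_\alpha(x)$ is largest. This largest value exceeds $3/4$. Hence $t_\alpha(x)>0$ for $\alpha\in I(x)$, so $x$ is interior to $D_{I(x)}$. Also, $I(x)=\{\alpha\}$ whenever $x\in C_\alpha$.

Since the $Y_\beta$ and $C_\beta$ are closed, each $x$ has an open neighborhood $O\subseteq D_{I(x)}$ with the following two properties. It is disjoint from every $C_\beta$ that does not contain $x$, and for some $c>0$ we have
\begin{equation}\label{gap}
\theta_\beta\le\theta_\alpha-c\quad\text{on }O\cap Y_\beta,\qquad\text{for all }\alpha\in I(x),\ \beta\notin I(x).
\end{equation}
Cover $X$ by finitely many such neighborhoods $O_\gamma$, with index sets $I_\gamma$ and a common $c$. Choose a subordinate partition of unity $\{\eta_\gamma\}$, and set
$$M_j'=\sum_\gamma\int\eta_\gamma\,d\mu^j_{I_\gamma}.$$
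If $O_\gamma$ meets $C_\alpha$ then $I_\gamma=\{\alpha\}$. Thus $C$ contributes $\sum_\alpha\mu_\alpha^j(C_\alpha)$ to both $M_j$ and $M'_j$. The contribution of $X-C$ to each lies between $0$ and $\nu(X-C)$. Hence
\begin{equation}\label{close}
|M_j-M'_j|<\delta.
\end{equation}

\medskip
\emph{Approximation of the metric.} For rational $\varepsilon>0$, choose $u_{\alpha,\varepsilon},v_{\alpha,\varepsilon}\in\FS(U_\alpha)$ within $\varepsilon^2$ of $u_\alpha,v_\alpha$. On $Y_\alpha$ define
$$u'_\alpha=u_{\alpha,\varepsilon}+\varepsilon a_\alpha,\qquad v'_\alpha=v_{\alpha,\varepsilon}+\varepsilon b_\alpha,\qquad \psi_\alpha=(u'_\alpha-v'_\alpha)-(u_\alpha-v_\alpha),$$
so $|\psi_\alpha-\varepsilon\theta_\alpha|\le2\varepsilon^2$. Let $\psi(x)$ be the maximum of the $\psi_\alpha(x)$ over all $\alpha$ with $x\in Y_\alpha$. When $4\varepsilon<c$, it follows from (\ref{gap}) that $\psi=\max_{\alpha\in I_\gamma}\psi_\alpha$ on $O_\gamma$. In particular, $\psi$ is continuous, and it tends uniformly to $0$ with $\varepsilon$.

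Consider the metric $\|\cdot\|e^{-\psi}$ on $L$. On $O_\gamma$, writing $I=I_\gamma$, its weight with respect to $s_I$ is
$$\max_{\alpha\in I}\bigl(u'_\alpha-v'_\alpha+\log|s_\alpha/s_I|\bigr)=u_\gamma-v_\gamma,$$
where
$$u_\gamma=\max_{\alpha\in I}\Bigl(u'_\alpha+\log|s_\alpha/s_I|+\sum_{\beta\in I-\{\alpha\}}v'_\beta\Bigr),\qquad v_\gamma=\sum_{\alpha\in I}v'_\alpha.$$
Both functions belong to $\FS(O_\gamma)$, so Theorem \ref{pl} applies to this metric. As $\varepsilon\to0$, we have $v_\gamma\to v_I$ and hence $u_\gamma\to u_I$ uniformly on $O_\gamma$, while the $O_\gamma$ and $\eta_\gamma$ stay fixed. By (M3) we obtain $\hchi_q(F,L)\le rS_q(M'_\bullet)$. Now use (\ref{close}) and let $\delta\to0$.
\end{proof}

\section{Formal models}\label{modelsec}

It remains to prove Theorem \ref{pl}. Throughout this section $k$ and $X$ are as in that theorem. We write $k^\circ$ for the valuation ring and $\widetilde k$ for the residue field.

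\subsection{The algebraic inequalities}
We need the strong algebraic Morse inequalities with coefficients in a coherent sheaf and in any characteristic. We include a proof, based on the type of resolution used in \cite{Kur} and in the appendix to \cite{BGJKM}.

\begin{lemma}\label{alg}
Let $V$ be an integral projective $\widetilde k$-scheme of dimension $n$, let $G$ be a coherent sheaf of generic rank $r$, and let $A$ and $B$ be globally generated line bundles. Then
$$\hchi_q(G,A\otimes B^{-1})\le r\sum_{j=0}^{\min(q,n)}(-1)^{q-j}\binom nj(A^{n-j}\cdot B^j).$$
\end{lemma}

\begin{proof}
Assume first that $A$ is ample. For sections $b_1,\dots,b_m$ of $B$ and $I\subseteq\{1,\dots,m\}$, let $G_I$ be the restriction of $G$ to the common zero scheme of the $b_i$ with $i\in I$. By avoiding finitely many associated points, we can choose the $b_i$ successively so that $b_i$ is not a zero divisor on $G_I$ for any $I\subseteq\{1,\dots,i-1\}$. Then $G_I=0$ for $|I|>n$.

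We claim that the alternating complex of restriction maps
$$G\to\bigoplus_{|I|=1}G_I\to\bigoplus_{|I|=2}G_I\to\cdots$$
resolves $G\otimes B^{-m}$. Indeed, let $K^\bullet$ be the analogous complex for $b_1,\dots,b_{m-1}$. Our complex is the total complex of the surjection $K^\bullet\to K^\bullet|_{\{b_m=0\}}$, whose kernel is $K^\bullet\otimes B^{-1}$. The claim follows by induction.

For large $m$, the sheaves $G\otimes A^m\otimes B^{-a}$ with $0\le a\le n$ have no higher cohomology. For $|I|=j\le n$, the Koszul resolution then shows that $G_I\otimes A^m$ has no higher cohomology and that
$$h^0(G_I\otimes A^m)=\sum_{a=0}^j(-1)^a\binom ja\chi(G\otimes A^m\otimes B^{-a}).$$
The polynomial $\chi(G\otimes A^m\otimes B^t)$ has degree at most $n$, and its part of degree $n$ is $r(mA+tB)^n/n!$. So the sum equals
$$r\,(A^{n-j}\cdot B^j)\frac{m^{n-j}}{(n-j)!}+O(m^{n-j-1}).$$
There are $\binom mj$ sets $I$ of size $j$. Hence the cohomology of $G\otimes A^m\otimes B^{-m}$ is that of a complex of vector spaces whose $j$th term has dimension
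$$N_j=r\binom nj(A^{n-j}\cdot B^j)\frac{m^n}{n!}+O(m^{n-1}).$$
The difference $S_q(N_\bullet)-\chi_q(G\otimes A^m\otimes B^{-m})$ is the rank of the $q$th differential, so it is nonnegative. This settles the ample case.

In general, fix a very ample $A_0$ and an integer $d\ge1$. Apply the ample case to the bundles $A^d\otimes A_0$ and $B^d\otimes A_0$ and to each of the sheaves $G\otimes(A\otimes B^{-1})^e$ with $0\le e<d$. This gives the inequality with $A+A_0/d$ and $B+A_0/d$ on the right side, and we let $d\to\infty$.
\end{proof}

\subsection{Specialization}\label{specsec}
We recall some facts about admissible formal models $\fX$ of $X$; see \cite{BL} and \cite[\S1, \S7]{Gub}. Every model is proper \cite[\S4]{Tem}. Any finite set of models is dominated by one with reduced special fiber $\fX_s$, and we can arrange that finitely many given compact analytic domains are generic fibers of open formal subschemes. Every coherent sheaf on $X$ extends to a $k^\circ$-flat coherent sheaf on $\fX$.

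A line bundle on a model defines a metric by giving its local generators norm $1$, and such metrics are called \emph{formal}. A metric is formal if and only if it has generators of norm $1$ locally for the $G$-topology. A formal metric over a compact analytic domain extends to a formal metric over $X$. For these two facts see \cite[Prop.~2.10, Prop.~2.7]{GM}.

Assume from now on that $\fX_s$ is reduced. The sections of a line bundle on $\fX$ are then exactly the sections of norm at most $1$ on the generic fiber. Each irreducible component $V$ of $\fX_s$ has dimension $n$, and its generic point is the reduction of a unique point $x_V\in X$. The last property of Monge--Amp\`ere measures that we need is proved in \cite[\S6.9]{CD}.

\medskip
\noindent(M4) Let $\fA_1,\dots,\fA_n$ be line bundles on $\fX$ whose metrics have weights $u_1,\dots,u_n\in\FS(U)$ on an open set $U\subseteq X$. Then on $U$
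$$\ddc u_1\wedge\dots\wedge\ddc u_n=\sum_{x_V\in U}(\fA_1\cdots\fA_n\cdot V)\,\delta_{x_V}.$$

For each $V$, use Chow's lemma to choose a birational morphism $\pi_V:V'\to V$ with $V'$ integral and projective.

\begin{lemma}\label{special}
Let $\fL$ be a line bundle on $\fX$ with generic fiber $L'$. Let $\fF$ be a flat coherent model of a sheaf $F$ of generic rank $r$. Then each pullback $\fF_{V'}$ has generic rank $r$, and
$$\hchi_q(F,L')\le\sum_V\hchi_q(\fF_{V'},\fL_{V'}).$$
\end{lemma}

\begin{proof}
Choose a nonempty affine open in $\fX$ that meets only the component $V$ and on which $\fF_s$ is free. By flatness and Nakayama's lemma, $\fF$ is free of the same rank there. The generic fiber of this open is an affinoid domain of dimension $n$, so it meets the dense Zariski-open set on which $F$ is locally free of rank $r$. This proves the first assertion.

The $k^\circ$-modules ${\rm H}^j(\fX,\fF\otimes\fL^m)$ are finitely presented \cite{Ull}. Each is therefore the direct sum of a free module, of rank $h^j(X,F\otimes L'^m)$, and some number $t_j$ of nonzero modules $k^\circ/ak^\circ$ with $a\neq0$. Flatness gives $t_0=0$. The universal coefficient sequence for the \v Cech complex of a finite affine covering gives
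$$h^j(\fX_s,\fF_s\otimes\fL_s^m)=h^j(X,F\otimes L'^m)+t_j+t_{j+1}.$$
Taking alternating sums, we get
$$\chi_q(F\otimes L'^m)=\chi_q(\fF_s\otimes\fL_s^m)-t_{q+1}\le\chi_q(\fF_s\otimes\fL_s^m).$$

The kernel and cokernel of $\fF_s\to\bigoplus_V\pi_{V*}\fF_{V'}$ are supported in dimension less than $n$, as are the sheaves ${\rm R}^i\pi_{V*}\fF_{V'}$ for $i>0$. After twisting by $\fL_s^m$, any such sheaf has cohomology of dimension $O(m^{n-1})$. (See \cite[Ex.~1.2.33]{Laz}; the proper case follows from the projective case by Chow's lemma and induction on the dimension.) Hence
$$\chi_q(\fF_s\otimes\fL_s^m)=\sum_V\chi_q(\fF_{V'}\otimes\fL_{V'}^m)+O(m^{n-1}),$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pl}]
Choose compact analytic domains $Z_\gamma\subseteq O_\gamma$ such that $Z_\gamma^\circ$ contains the support of $\eta_\gamma$. Since $|k^\times|=\R_{>0}$, there is an integer $d\ge1$ such that for all $\gamma$
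$$du_\gamma=\log\max_i|g_{\gamma i}|,\qquad dv_\gamma=\log\max_l|h_{\gamma l}|$$
for finite families of functions without common zeros. The metrics on $\OO_{Z_\gamma}$ that give the section $1$ the weights $du_\gamma$ and $dv_\gamma$ are formal, and we extend them to formal metrics on $\OO_X$. Let $s_\gamma$ be the generator of $L$ with weight $u_\gamma-v_\gamma$. The section $s_\gamma^d\,g_{\gamma i}/h_{\gamma l}$ has norm $1$ on the domain where $|g_{\gamma i}|$ and $|h_{\gamma l}|$ realize the two maxima, so the metric on $L^d$ is formal too.

Choose one model $\fX$ with reduced special fiber on which these metrics come from line bundles $\fA_\gamma$, $\fB_\gamma$, and $\fL$, and on which each $Z_\gamma$ comes from an open formal subscheme $\fZ_\gamma$. Over $\fZ_\gamma$, the $g_{\gamma i}$ are sections of $\fA_\gamma$. They generate it, since at each point one of them has norm $1$. Likewise the $h_{\gamma l}$ generate $\fB_\gamma$. The isometry defined by $s_\gamma^d$ identifies $\fL$ with $\fA_\gamma\otimes\fB_\gamma^{-1}$ over $\fZ_\gamma$.

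Suppose that $\eta_\gamma(x_V)>0$. Since $X$ has no boundary and $x_V\in Z_\gamma^\circ$, the point $x_V$ is an inner point of $Z_\gamma$ in the sense of Berkovich. The closure of its reduction in $(\fZ_\gamma)_s$ is therefore proper, by Temkin's theory of reduction of germs (\cite{Tem}; see \cite[Lemme~6.5.1]{CD}). This closure is the dense open subset $V\cap\fZ_\gamma$ of $V$, so $V\subseteq\fZ_\gamma$. Thus the decomposition of the metric near the single point $x_V$ expresses $\fL$ as a difference of globally generated bundles on all of $V$.

Fix $0\le e<d$ and a flat coherent model $\fF$ of $F\otimes L^e$. By Lemma \ref{alg} and (M4), whenever $\eta_\gamma(x_V)>0$ we have
$$\hchi_q(\fF_{V'},\fL_{V'})\le r\,d^n\,S_q\bigl(\mu_\gamma^\bullet(\{x_V\})\bigr).$$
Multiply by $\eta_\gamma(x_V)$ and sum over $\gamma$ and $V$. By (M4), the restriction of $\mu^j_\gamma$ to $Z^\circ_\gamma$ is carried by the points $x_V$. Lemma \ref{special} therefore gives
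$$\hchi_q(F\otimes L^e,L^d)\le r\,d^n\,S_q(M_\bullet).$$
This holds for every residue $e$ modulo $d$, which proves the theorem.
\end{proof}

The proofs of Theorems \ref{local} and \ref{morse} are now complete.

\section{Moishezon spaces and K\"ahler forms}\label{appsec}

In this section the absolute value of $k$ is nontrivial. Both applications rest on the case $q=1$ of Theorem \ref{morse}, which gives
\begin{equation}\label{lower}
h^0(X,L^m)\ge\frac{m^n}{n!}\int_{X(\le1)}c_1(\overline L)^n+o(m^n).
\end{equation}
If the curvature is semipositive, then $X(j)$ is negligible for $j\ge1$, and the integral is the total mass of the positive measure $c_1(\overline L)^n$.

\subsection{The Grauert--Riemenschneider criterion}

\begin{proof}[Proof of Theorem \ref{gr}]
By (\ref{lower}), it remains only to produce the meromorphic functions. We show that for large $m$ the image of the meromorphic map defined by ${\rm H}^0(X,L^m)$ lies in no projective subvariety of dimension less than $n$. This can be checked after extending the ground field, so we may assume that $k$ is as in \S\ref{modelsec}.

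Choose a model $(\fX,\fL)$ of $(X,L)$ with reduced special fiber \cite[Prop.~6.2.13]{CD}. The module ${\rm H}^0(\fX,\fL^m)$ is free of rank $h^0(X,L^m)$, and its reduction injects into $\bigoplus_V{\rm H}^0(V',\fL_{V'}^m)$. Hence there is $c'>0$ such that, for each large $m$, the image $W$ in one of the summands has dimension at least $c'm^n$.

On each $V'$ fix a very ample line bundle $A$ such that $A\otimes\fL_{V'}^{-1}$ has a nonzero section. We may then regard $W$ as a subspace of ${\rm H}^0(V',A^m)$. Let $T$ be the closure of the image of the rational map defined by $W$, and let $a=\dim T$. Since $T$ is integral and lies in no hyperplane, $\dim W\le\deg T+a$. Intersecting $V'$ with $n-a$ general members of $|A|$ and $a$ general members of $W$, we get $\deg T\le m^a(A^n)$ by B\'ezout's inequality. For large $m$ this forces $a=n$.

Thus there are sections $s_0,\dots,s_n$ of $\fL^m$ such that the reductions of the $s_i/s_0$ on $V$ are algebraically independent over $\widetilde k$. A nonzero polynomial relation among the $s_i/s_0$ over $k$ could be scaled so that its largest coefficient has absolute value $1$, and would then reduce to a nonzero relation on $V$. So no such relation exists.
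\end{proof}

\subsection{The embedding theorem}
We need the analogue of Grauert's ampleness criterion \cite{Gra}. The argument is the usual one for the Nakai--Moishezon criterion, and we give it in order to check that it does not presuppose algebraicity.

\begin{lemma}\label{nakai}
Let $L$ be a line bundle on a proper $k$-analytic space $X$. Assume that $h^0(Z,L^m)$ is unbounded as $m\to\infty$ for every integral closed analytic subspace $Z$ of positive dimension. Then $X$ is projective and $L$ is ample.
\end{lemma}

\begin{proof}
It suffices to show that some positive power $L^m$ is globally generated. Indeed, let $f:X\to\PP^N$ be the resulting map. On a reduced irreducible component $Z$ of the fiber over a rigid point, $L^m$ is trivial. So $h^0(Z,L^i)$ is periodic in $i$, and $\dim Z=0$. Thus $f$ is proper with finite fibers, hence finite \cite[9.6.3]{BGR}, and we conclude by GAGA.

We use induction on $\dim X$, the case of dimension $0$ being clear. Suppose first that $X$ is integral. Choose a nonzero section $s$ of some $L^a$ with $a>0$, and let $D$ be its zero scheme. By induction $L|_D$ is ample. The exact sequences
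$$0\to L^{(m-1)a}\to L^{ma}\to L^{ma}|_D\to0$$
show that ${\rm H}^1(X,L^{(m-1)a})\to{\rm H}^1(X,L^{ma})$ is surjective for large $m$. These spaces are finite-dimensional, so the maps are eventually bijective. All sections of $L^{ma}|_D$ then lift to $X$. Hence for large $m$ the bundle $L^{ma}$ is globally generated along $D$, and $s^m$ generates it elsewhere.

For general $X$, every coherent sheaf $F$ has a finite filtration whose successive quotients are sheaves on the reduced irreducible components. We now know that $L$ is ample on these, so ${\rm H}^1(X,F\otimes L^m)=0$ for large $m$. Taking $F$ to be the ideal of a rigid point shows that this point is not a base point of $L^m$ for large $m$. The base loci of the $L^{m!}$ form a decreasing, hence stationary, sequence of closed analytic subsets. Its limit has no rigid point, so it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kodaira}]
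The remark after (\ref{lower}) shows that (c) implies (d). That (d) implies (a) follows from Lemma \ref{nakai} and from (\ref{lower}) applied to each $Z$.

Assume (a), and let sections $z_0,\dots,z_N$ of $L^m$ define a closed immersion into $\PP^N$. Give $L$ the smooth metric whose weight with respect to a local generator $s$ is
$$\frac1m\rmax_1\bigl(\log|z_0/s^m|,\dots,\log|z_N/s^m|\bigr).$$
Its curvature $\omega$ is semipositive. Let $x\in X$, say with $z_0(x)\ne0$. On $\{z_0\ne0\}$ we have $\omega=\ddc\rho$, where
$$\rho=\frac1m\rmax_1\bigl(0,\log|z_1/z_0|,\dots,\log|z_N/z_0|\bigr).$$
Choose $c>\rho(x)$ and put $\theta=\rmax_1(\rho,c)-\rho$. This function is positive at $x$ and vanishes where $\rho\ge c+1$. It is therefore supported in the interior of the strictly affinoid domain $\{\max_i|z_i/z_0|\le R\}$ for large $R\in|k^\times|$, and it extends by zero to a smooth function on $X$. The form $\omega+\ddc\theta$ is semipositive because $\rmax_1(\rho,c)$ is psh. This proves (b).

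Finally, assume (b), and let $\omega$ be the curvature form. Let $Z$ be an integral closed analytic subspace of dimension $d>0$. By the equality in Theorem \ref{morse}, the number $\int_Z\omega^d$ is the same for all smooth metrics on $L$. To prove (c), it therefore suffices to find one smooth metric whose curvature $\omega'$ satisfies $\int_Z\omega'^d>0$.

Choose a rigid point $x\in Z$, and let $\theta$ be as in Definition \ref{kahler}, supported in the interior of a strictly affinoid domain $Y$. Write $\theta(x)=5\delta$ and put $G=\{\theta>4\delta\}$. By bounding generators of the ideal of $x$, we find a strictly affinoid Weierstrass domain $Y'$ of $Y$ with $x\in Y'\subseteq G$. Noether normalization gives a finite surjection $(t_1,\dots,t_d)$ from $Z\cap Y'$ onto the closed unit polydisc. The image of $\OO(Y)$ is dense in $\OO(Z\cap Y')$, so we may replace the $t_i$ with members of $\OO(Y)$ that differ from them by less than $1/2$ on $Z\cap Y'$. After this replacement, the map $(\log|t_i|)_i$ still carries the compact domain
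$$Z'=Z\cap Y'\cap\{|t_i|\ge1/2\text{ for all }i\}$$
onto the cube $[-\log2,0]^d$.

Let $\varphi$ be a smooth nondecreasing convex function on $\R$ that is constant near $-\infty$ and has $\varphi''>0$ on $[-1,0]$. The function $w=\sum_i\varphi(\log|t_i|)$ is bounded on $Y$, and is smooth and psh on $Y^\circ$. By (M1) on $Z$, the measure $(\ddc w|_Z)^d$ gives positive mass to $Z'$.

Choose $\varepsilon>0$ with $|\varepsilon w|<\delta$ on $Y$, and put
$$\theta'=\rmax_\delta(0,\ \theta-2\delta+\varepsilon w)$$
on $Y^\circ$. This vanishes wherever $\theta$ does, so it extends by zero to a smooth function on $X$. The form $\omega'=\omega+\ddc\theta'$ is the curvature of the metric $\|\cdot\|e^{-\theta'}$. If $\rho$ is a local weight of the original metric, then $\rho$ and $\rho+\theta$ are psh, and on $Y^\circ$ the new weight is $\rmax_\delta(\rho,\ \rho+\theta-2\delta+\varepsilon w)$. So $\omega'$ is semipositive on $X$. On $G$ we have $\theta'=\theta-2\delta+\varepsilon w$, and hence
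$$\omega'=(\omega+\ddc\theta)+\varepsilon\,\ddc w.$$
Both summands are semipositive, and the form ${\rm D}$ of (M1) is nonnegative on positive semidefinite matrices. Therefore
$$\int_Z\omega'^d\ge\varepsilon^d\int_{Z'}(\ddc w)^d>0,$$
which proves (c).
\end{proof}

\begin{thebibliography}{BGJKM}

\bibitem[An]{Ang} F. Angelini, \emph{An algebraic version of Demailly's asymptotic Morse inequalities}, Proc. Amer. Math. Soc. \textbf{124} (1996), 3265--3269.

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, \emph{Formal and rigid geometry I}, Math. Ann. \textbf{295} (1993), 291--317.

\bibitem[BGJKM]{BGJKM} J. I. Burgos Gil, W. Gubler, P. Jell, K. K\"unnemann, F. Martin, \emph{Differentiability of non-archimedean volumes and non-archimedean Monge--Amp\`ere equations} (with an appendix by R. Lazarsfeld), Algebr. Geom. \textbf{7} (2020), 113--152.

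\bibitem[Ca1]{Cad1} B. Cadorel, \emph{Generalized algebraic Morse inequalities and jet differentials}, arXiv:1912.03952.

\bibitem[Ca2]{Cad2} B. Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207.

\bibitem[CD12]{CD} A. Chambert-Loir, A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277v1 (2012).

\bibitem[CD25]{CD25} A. Chambert-Loir, A. Ducros, expanded version of \cite{CD}, arXiv:1204.6277 (2025).

\bibitem[CT]{CT} B. Conrad, M. Temkin, \emph{Non-archimedean analytification of algebraic spaces}, J. Algebraic Geom. \textbf{18} (2009), 731--788.

\bibitem[De1]{Dem} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985), no.~4, 189--229.

\bibitem[De2]{DemBook} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

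\bibitem[Gr]{Gra} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962), 331--368.

\bibitem[GR]{GR} H. Grauert, O. Riemenschneider, \emph{Verschwindungss\"atze f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen}, Invent. Math. \textbf{11} (1970), 263--292.

\bibitem[Gu]{Gub} W. Gubler, \emph{Local heights of subvarieties over non-archimedean fields}, J. Reine Angew. Math. \textbf{498} (1998), 61--113.

\bibitem[GJR]{GJR} W. Gubler, P. Jell, J. Rabinoff, \emph{Forms on Berkovich spaces based on harmonic tropicalizations}, arXiv:2111.05741.

\bibitem[GM]{GM} W. Gubler, F. Martin, \emph{On Zhang's semipositive metrics}, Doc. Math. \textbf{24} (2019), 331--372.

\bibitem[K\"u]{Kur} A. K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. \textbf{128} (2006), 1475--1519.

\bibitem[La]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

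\bibitem[Ri]{Ric} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. \textbf{175} (1968), 257--286.

\bibitem[Si]{Siu} Y.-T. Siu, \emph{A vanishing theorem for semipositive line bundles over non-K\"ahler manifolds}, J. Differential Geom. \textbf{19} (1984), 431--452.

\bibitem[Te]{Tem} M. Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. \textbf{318} (2000), 585--607.

\bibitem[Ul]{Ull} P. Ullrich, \emph{The direct image theorem in formal and rigid geometry}, Math. Ann. \textbf{301} (1995), 69--104.

\end{thebibliography}

\end{document}
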